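\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\def\fj{{\mathfrak j}}\def\fm{{\mathfrak m}}
\def\fq{{\mathfrak q}}\def\fQ{{\mathfrak Q}}
\def\be{{\mathbf e}}
\def\bC{{\mathbb C}}\def\bD{{\mathbb D}}\def\bN{{\mathbb N}}
\def\bP{{\mathbb P}}\def\bQ{{\mathbb Q}}\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}\def\boR{{\mathbf R}}
\def\cG{{\mathcal G}}\def\cI{{\mathcal I}}\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}\def\cV{{\mathcal V}}\def\cX{{\mathcal X}}
\def\Gr{{\rm Gr}}\def\Sp{{\rm Sp}}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\hp}{hp}

\begin{document}
\title{Symmetry and semicontinuity of the spectrum of arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We attach a spectrum to every isolated singularity, with no complete
intersection or smoothability hypothesis, and prove that it is
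symmetric and semicontinuous under all flat deformations. For complete
intersections it is the spectrum of Ebeling and Steenbrink. This solves
a problem left open by Dimca, Maisonobe and Saito. The construction
applies to any subscheme and gives one spectrum in each dimension. For
an isolated singularity, their non-unipotent parts give the
multiplicities of all the non-integral jumping coefficients, and the
non-integral roots of the $b$-function modulo $\bZ$. Varchenko's bound
and his $\mu$-constant theorem are extended to arbitrary isolated
singularities.
\end{abstract}
\maketitle

\centerline{\bf Introduction}

\bigskip\noindent
The spectrum of an isolated hypersurface singularity [18] owes most of
its applications to two properties: it is symmetric, and it is
semicontinuous under deformations [19], [22]. Ebeling and Steenbrink [9]
found a spectrum with both properties for isolated complete intersection
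singularities. Dimca, Maisonobe and Saito [7] then defined a spectrum of
arbitrary subvarieties by means of the Verdier specialization. For
complete intersections it omits the integral terms which are added in
[9] to obtain the two properties, and they point out that extending the
construction of [9] to arbitrary singularities looks difficult, see [7],
Remark~(1.3)(iv). Indeed, that construction uses two successive generic
smoothings, whereas a singularity may have no smoothing, or several
smoothings with different Milnor numbers. The present paper gives such
an extension.

Let $X$ be a closed subscheme of a smooth complex algebraic variety $Y$
of dimension $n$, with ideal $\cI_X$. Let $\fq\supset\cI_X$ be an ideal
having $x$ as an isolated zero. For $0\le d<n$, put $c=n-d$, and take
general elements $g_1,\dots,g_c$ of $\cI_X$ and $h$ of $\fq$. Near $x$
the mixed Hodge module
$$
H_d=\varphi_h\,\varphi_{g_c}\,\psi_{g_{c-1}}\cdots\psi_{g_1}\bQ_Y[n]
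$$
is supported at $x$, so we regard it as a mixed Hodge structure. Write
$\be(a)=\exp(2\pi ia)$. For $a,b\in[0,1)$, let $H_d^{a,b}$ be the
subspace of its complexification on which the semisimple monodromies of
$g_c$ and $h$ act by $\be(a)$ and $\be(b)$. We define
$$
\Sp_d(X,\fq,x)=\sum_{p,a,b}\dim\Gr_F^pH_d^{a,b}\;t^{p+a+b},
$$
see (1.3). The sum of the terms with $a\ne0$ is denoted by $\Sp'_d$.

We call $(X,x)$ an isolated singularity of dimension $d$ if
$\dim_xX=d$ and $X\setminus\{x\}$ is smooth of pure dimension $d$ near
$x$. Its Jacobian ideal $\fj$ is generated by $\cI_X$ and the minors of
size $n-d$ of the Jacobian matrix. The {\it spectrum} of the singularity
is
$$
\Sp(X,x)=\Sp_d(X,\fj,x),
$$
which is understood to be $0$ at a smooth point.

\medskip\noindent
{\bf Theorem~1.} {\it {\rm (i)} The polynomials $\Sp_d$, $\Sp'_d$ depend
only on the germ $(X,x)$ and on $\fq\cO_X$. Their coefficients are
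nonnegative, and they are invariant under
$t^{\alpha}\mapsto t^{d+1-\alpha}$.

\smallskip\noindent
{\rm (ii)} For an isolated complete intersection singularity,
$\Sp(X,x)$ is the spectrum of Ebeling and Steenbrink.

\smallskip\noindent
{\rm (iii)} An isolated singularity without embedded point is smooth if
and only if $\Sp(X,x)=0$.}

\medskip
For fractional Laurent polynomials $P,Q$, we write $P\succeq Q$ if, for
every $\alpha\in\bR$, the coefficients of $P-Q$ with exponent in
$[\alpha,\alpha+1)$ have a nonnegative sum. The intervals
$(\alpha,\alpha+1]$ define the same relation. Our main result is the
following.

\medskip\noindent
{\bf Theorem~2.} {\it Let $\{X_{\tau}\}$ be a flat family over a smooth
curve, and assume that $(X_0,x)$ is an isolated singularity of dimension
$d$. Then for small $\tau\ne0$
$$
\Sp(X_0,x)\succeq\sum_y\Sp(X_{\tau},y),
$$
where $y$ runs over the singular points of $X_{\tau}$ near $x$ at which
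$X_{\tau}$ has dimension $d$.}

\medskip
Thus a single invariant controls the adjacencies on all the components
of the versal deformation. For $d\le1$ a general complete intersection
containing $X$ has an isolated singularity, and the construction reduces
to that of [9]. For $d\ge2$ this complete intersection is in general
singular along a divisor of $X$. The functor $\varphi_h$ then produces a
finite-dimensional space without destroying the self-duality. We take
$h$ in the Jacobian ideal because it then deforms to a function
vanishing at all the singular points of $X_{\tau}$.

Theorem~2 is a special case of Th.~(3.2), which allows non-isolated
singularities provided that the family is trivial outside a point. A
hypothesis of this kind is needed, see Remark~(4.3). We also get the
following extension of Varchenko's bound [22].

\medskip\noindent
{\bf Corollary~1.} {\it Let $V\subset\bP^n$ be a reduced subvariety of
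pure dimension $d\ge1$ with isolated singularities. Take a hyperplane
which avoids them and is transversal to $V$. Let $K$ be the
corresponding scheme-theoretic hyperplane section of the affine cone of
$V$. Then
$$
\Sp(K,0)\succeq\sum_{y\in V}\Sp(V,y).
$$}

We next describe the relation to the invariants studied in [7]. Let
$\cG(Y,\alpha X)$ be the graded pieces of the multiplier ideals, and
$b_{f,x}(s)$ the local $b$-function of a system $f$ of generators of
$\cI_X$, see [5]. For an irreducible component $\Lambda$ of the fiber
$(N_XY)_x$ of the normal cone, let $m_{\Lambda,\alpha}$ be the
coefficients of the spectrum of [7].

\medskip\noindent
{\bf Theorem~3.} {\it Assume that $\cI_X\ne0$ and that $X\setminus\{x\}$
is smooth. Then $\Sp'_d=\sum_{\alpha}m_{d,\alpha}t^{\alpha}$ is
independent of $\fq$, and its exponents are not integers. Moreover

\smallskip\noindent
{\rm (i)} For $\beta\in(0,1)\cap\bQ$ and $i\in\bN$,
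$$
\dim\cG(Y,(\beta+i)X)_x=\sum_{d=0}^{n-1}\binom{i}{n-1-d}\,m_{d,\beta}.
$$
{\rm (ii)} The non-integral roots of $b_{f,x}(-s)$ and the exponents of
the $\Sp'_d$ $(0\le d<n)$ have the same image in $\bQ/\bZ$.

\smallskip\noindent
{\rm (iii)} For $d=n-\dim(N_XY)_x$ and $\alpha\notin\bZ$,
$$
m_{d,\alpha}=\sum_{\Lambda}\deg\bP(\Lambda)\cdot m_{\Lambda,\alpha},
$$
where $\Lambda$ runs over the reduced components of maximal dimension.}

\medskip
For a hypersurface, (i) is a theorem of Budur [4]. It was shown in [1],
[14] for ideals of finite colength that the left-hand side is a
polynomial in $i$. Here its coefficients are identified with Hodge
numbers. In particular (i) determines the least $i$ for which $\beta+i$
is a jumping coefficient, compare [7], Theorem~3. Part (ii) gives an
equality where that theorem has an inclusion.

Put $\mu_d(X,x)=\dim H_d$ when $\fq$ is the maximal ideal $\fm$. For an
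isolated hypersurface singularity, $\mu_{n-1}$ is the Milnor number, and
the next statement is due to Varchenko [21].

\medskip\noindent
{\bf Corollary~2.} {\it In Theorem~2, let the $X_{\tau}$ be embedded in
$Y$, and let $x_{\tau}\in X_{\tau}$ be a section through $x$. If
$\mu_k(X_{\tau},x_{\tau})$ is constant, then so are
$\Sp_k(X_{\tau},\fm,x_{\tau})$ and $\Sp'_k$ for $\tau$ near $0$. If this
holds for all $k$, then the non-integral jumping coefficients at
$x_{\tau}$ and their multiplicities are constant.}

\medskip
The main step of the proof compares $\varphi_g\psi_{\tau}M$ with
$\psi_{\tau}\varphi_gM$ for any mixed Hodge module $M$ and a function
$g$ whose critical points need not be isolated, see Prop.~(2.1). Related
inequalities for isolated critical points are found in [2], [9], [13],
[19]. Our twist by Kummer sheaves is a form of Varchenko's device of
adding a power of a new variable [22]. Spectra of iterated vanishing
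cycles were considered in [10], [17].

Section~1 contains the construction. Section~2 is devoted to
Prop.~(2.1). The theorems and corollaries are deduced in Section~3, and
Section~4 gives examples.

\bigskip\bigskip
\centerline{\bf 1. Spectrum}

\bigskip
This section fixes the conventions and constructs the spectra.

\medskip\noindent
{\bf 1.1.~Nearby and vanishing cycles.}
We use algebraic mixed Hodge modules [15]. For a function $g$, the
functors $\psi_g$, $\varphi_g$ are shifted so as to be exact. They carry
the semisimple part $T_s$ of the monodromy, and their non-unipotent
parts agree. For a local system on a punctured disk we use the
counterclockwise monodromy. Thus a residue $\alpha$ corresponds to the
eigenvalue $\be(-\alpha)$, as in [7].

Let $i$, $j$ be the inclusions of $g^{-1}(0)$ and of its complement.
The module $\psi_gM$ depends only on $j^*M$. Up to the monodromy, it is
unchanged by a base change $g=\rho^e$. Both functors commute with proper
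direct images and smooth pull-backs. By [15], 2.24 and 2.6, we have
$$
i^*M=C(\psi_{g,1}M\to\varphi_{g,1}M),\quad
i^*j_*j^*M=C(\psi_{g,1}M\to\psi_{g,1}M(-1)),
\leqno(1.1.1)
$$
$$
\bD\psi_gM=(\psi_g\bD M)(-1),\quad\bD\varphi_{g,1}M=\varphi_{g,1}\bD M.
\leqno(1.1.2)
$$
Here $C$ is the mapping cone, and the duality pairs inverse eigenvalues.

Let $K$ be a bounded complex of mixed Hodge structures with an
automorphism of finite order. Denoting eigenspaces by a subscript, put
$$
\spc K=\sum_{k,p}\,\sum_{0\le a<1}(-1)^k\dim\Gr_F^p(H^kK)_{\be(a)}\,t^{p+a}.
$$
Let $\hp K$ be the same sum with $t^p$ in place of $t^{p+a}$. Both are
additive in distinguished triangles. We write $M_x$ for the stalk
$i_x^*M$.

For $\gamma\in\bQ$, let $L_{\gamma}$ be the rank one local system on
$\bC^*$ with monodromy $\be(\gamma)$ and Hodge type $(0,0)$. It is an
eigensheaf of the direct image of the constant sheaf by a cyclic
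covering. Constructions involving $L_{\gamma}$ are made with this direct
image, and the eigenspace is taken at the end. Tensoring with
$g^*L_{\gamma}$ changes $\psi_gM$ only by multiplying its monodromy by
$\be(\gamma)$. Put $M^{\gamma}=j_*(j^*M\otimes g^*L_{\gamma})$. For
$g(x)=0$, (1.1.1) gives
$$
\spc(\varphi_gM)_x=\spc(\psi_gM)_x+\hp M_x,
\leqno(1.1.3)
$$
$$
\hp M^{\gamma}_x=(t-1)\hp\,(\psi_gM)_{x,\be(-\gamma)}.
\leqno(1.1.4)
$$

\medskip\noindent
{\bf 1.2.~Transversal slices.}
A Whitney stratification is called {\it adapted} to $(M,g)$ if
$g^{-1}(0)$ is a union of strata and the cohomology sheaves of the
complex underlying $M$ are locally constant on the strata. We need three
standard facts.

\smallskip
(a) An adapted stratification satisfies Thom's condition $(a_g)$, see
[3].

\smallskip
(b) Restriction to a smooth subvariety transversal to the strata,
shifted by the codimension, commutes with $\psi_g$ and $\varphi_g$,
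compare [8]. (This restriction is exact and commutes with $j_!$ and
$j_*$ for modules constructible with respect to the stratification.
Beilinson's construction obtains $\psi_g$, $\varphi_g$ from these
functors, see [16].)

\smallskip
(c) Given finitely many pairs $(M,g)$, there is a canonical
stratification adapted to all of them. It is obtained by removing the
bad loci successively, and it commutes with pull-back by local analytic
submersions, see [20], Ch.~VI.

\medskip\noindent
{\bf 1.3.~Definition.}
Shrink $Y$ so that $x$ is the only zero of $\fq$. Choose generators
$f_1,\dots,f_r$ of $\cI_X$ and $u_1,\dots,u_{r'}$ of $\fq$. Let $A$ be
the affine space with coordinates $v_{ik}$, $w_k$. On $Y\times A$ put
$$
G_i=\sum_kv_{ik}f_k\quad(1\le i\le c),\qquad G_{c+1}=\sum_kw_ku_k.
$$
Starting from $\cM_0=\bQ_{Y\times A}[n+\dim A]$, define
$$
\cM_i=\psi_{G_i}\cM_{i-1}\quad(0<i<c),\qquad
\cM_i=\varphi_{G_i}\cM_{i-1}\quad(i=c,\,c+1).
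$$
Where $u_k\ne0$, the function $G_{c+1}$ can replace the coordinate
$w_k$, on which $\cM_c$ does not depend. Hence $\cM_{c+1}$ is supported
on $\{x\}\times A$. On a dense open subset of $A$ it is therefore a
shifted variation of mixed Hodge structure. It has two commuting
automorphisms of finite order, coming from $G_c$ and $G_{c+1}$. We let
$H_d$ be a general fiber, and define $\Sp_d$, $\Sp'_d$ as in the
introduction. For $d\ge n$ we set $H_d=0$. We shall also use
$$
\Sp^{\flat}_d(X,\fq,x)=\sum_{p,a,b}\dim\Gr_F^pH_d^{a,b}\;t^{p+a}.
$$

For general $v\in A$, the slice $Y\times\{v\}$ is transversal to a
stratification adapted to all the $(\cM_{i-1},G_i)$. Let $g_i$ be the
restrictions of the $G_i$, and $h=g_{c+1}$. By (1.2)(b), the shifted
restrictions $M_i$ of the $\cM_i$ are obtained from $\bQ_Y[n]$ and the
$g_i$ by the same formulas. This is the description of $H_d$ given in
the introduction.

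\medskip\noindent
{\bf 1.4.~Proposition.} {\it The numbers $\dim\Gr_F^pH_d^{a,b}$ are
independent of the generators and of the embedding of $X$.}

\medskip\noindent
{\it Proof.}
If a generator of $\cI_X$ or of $\fq$ is added, the new functions $G_i$
are the pull-backs of the old ones by a smooth surjection
$Y\times A'\to Y\times A$ over $Y$. This gives the first assertion.

The construction is local for the \'etale topology. Comparing two
embeddings with their product, we need only replace $Y$, $\cI_X$, $\fq$
by $Y\times\bC$, $(\cI_X,z)$, $(\fq,z)$, where $z$ is the new
coordinate. Then $c$ increases by one. Include the $f_k$ among the
$u_k$, and restrict to the open set of parameters where the coefficient
of $z$ in $G_1$ is nonzero. There $G_1$ is a submersion, so $H_n=0$. For
$d<n$, the module $\cM_1$ is the constant one on $\{G_1=0\}$, where $z$
is a linear combination of the $f_k$. After this substitution, the
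remaining $G_i$ are the pull-backs of the functions for $X\subset Y$ by
a smooth map of the parameter spaces. This proves the second assertion.

\bigskip\bigskip
\centerline{\bf 2. Iterated vanishing cycles}

\bigskip
This section measures the failure of two vanishing or nearby cycle
functors to commute at a point.

\medskip\noindent
{\bf 2.1.~Proposition.} {\it Let $M$ be a mixed Hodge module on a smooth
variety $Z$. Let $g,\tau$ be functions vanishing at $x\in Z$, with
$\tau$ a submersion. Assume that $\tau^{-1}(0)$ is transversal outside
$x$ to a stratification adapted to $(M,g)$. Then
$$
\hp(\psi_g\psi_{\tau}M)_x=\hp(\psi_{\tau}\psi_gM)_x,
\leqno(2.1.1)
$$
$$
\spc(\varphi_g\psi_{\tau}M)_x\succeq\spc(\psi_{\tau}\varphi_gM)_x,
\leqno(2.1.2)
$$
where $\spc$ refers to the monodromy of $g$. If $M$ has an automorphism
of finite order, the same holds on each of its eigenspaces.}

\medskip
The proof is given in (2.4), after two lemmas. All its steps respect the
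eigenspaces of such an automorphism, so we omit it from the notation.

Let $N$ be a bounded complex of mixed Hodge modules on $\bC^*$ with
coordinate $z$, and let $j:\bC^*\to\bC$ be the inclusion. Put
$$
\psi_0N=\psi_zN,\quad\psi_{\infty}N=\psi_{1/z}N,\quad
R(N)=\boR\Gamma(\bC,j_!N).
$$
On both $\psi_0N$ and $\psi_{\infty}N$ we use the monodromy along a
circle which is counterclockwise in $z$.

\medskip\noindent
{\bf 2.2.~Lemma.} {\it If $\varphi_{z-z_0}N$ is concentrated in degree
$0$ for every $z_0\in\bC^*$, then}
$$
\spc\psi_{\infty}N-\spc\psi_0N+\hp R(N)\succeq0.
$$

\medskip\noindent
{\it Proof.}
Let $P$ be the left-hand side. For $p\in\bZ$ and
$\gamma\in[0,1)\cap\bQ$, let $P_p(\gamma)$ be the sum of its
coefficients with exponent in $[p-\gamma,p+1-\gamma)$. We claim that
$$
P_p(\gamma)=\sum_k(-1)^k\dim\Gr_F^pH^kR(N\otimes L_{\gamma}).
\leqno(2.2.1)
$$
This implies the lemma. Indeed, $j_!(N\otimes L_{\gamma})$ has no
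cohomology on a small disk around $0$. Enlarging the disk, we see that
$R(N\otimes L_{\gamma})$ is an iterated extension of the complexes of
vector spaces $\varphi_{z-z_0}N$. It is therefore concentrated in degree
$0$.

We prove (2.2.1) for arbitrary $N$. Both sides are additive in $N$, and
they agree if $N$ has finite support. So we may assume $N=k_*V[1]$,
where $V$ is a polarizable variation of Hodge structure on
$U=\bP^1\setminus\Sigma$ and $k:U\to\bC^*$ is an open inclusion. Since
$\hp\psi_0N=\hp\psi_{\infty}N$, the formula holds for $\gamma=0$. For
$*=0,\infty$, put
$$
e_p^*=\sum_{1-\gamma\le a<1}\dim\Gr_F^p(\psi_*N)_{\be(a)},\qquad
e_p=e_p^{\infty}-e_p^0.
$$
The definition of $P$ gives $P_p(\gamma)-P_p(0)=e_{p-1}-e_p$.

Let $\cV_{\gamma}$ be the Deligne extension of $V\otimes L_{\gamma}$ to
$\bP^1$ whose residues have eigenvalues in $(0,1]$ at $0$ and in $[0,1)$
at the other points of $\Sigma$. Its filtered logarithmic de Rham
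complex, placed in degrees $-1,0$, calculates $R(N\otimes L_{\gamma})$,
see [15], 3.11. Hence the right-hand side of (2.2.1) is
$$
\chi\big(\Omega^1_{\bP^1}(\log\Sigma)\otimes\Gr_F^{p-1}\cV_{\gamma}\big)
-\chi\big(\Gr_F^p\cV_{\gamma}\big).
$$
Realize $L_{\gamma}$ on the trivial line bundle with residue $-\gamma$
at $0$ and $\gamma$ at $\infty$, and tensor it with $\cV_0$. The residue
attached to the eigenvalue $\be(a)$ becomes $1-a-\gamma$ at $0$ and
$a+\gamma$ at $\infty$. It leaves the prescribed interval exactly when
$a\ge1-\gamma$. To obtain $\cV_{\gamma}$, we must shrink the lattice
along these eigenspaces at $0$ and enlarge it along them at $\infty$.
Thus
$$
\deg\Gr_F^p\cV_{\gamma}=\deg\Gr_F^p\cV_0+e_p.
$$
The right-hand side of (2.2.1) therefore also changes by $e_{p-1}-e_p$,
and the claim is proved.

\medskip\noindent
{\bf 2.3.~Lemma.} {\it In the situation of {\rm (2.1)}, let
$\Phi=(g,\tau):Z\to\bC^2$, and let $(s,\tau)$ be the coordinates of
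$\bC^2$. Let $B_{\varepsilon}$ be a sufficiently small closed ball
around $x$, and let
$\cK_{\varepsilon}=\boR\Phi_*(M|_{B_{\varepsilon}})$ be the direct image
of the underlying complex of sheaves. Then the following hold near the
origin of $\bC^2$.

\smallskip\noindent
{\rm (i)} For each $\varepsilon'\in(0,\varepsilon)$, the restriction
$\cK_{\varepsilon}\to\cK_{\varepsilon'}$ is an isomorphism of germs. We
denote this germ by $\cK$.

\smallskip\noindent
{\rm (ii)} The cohomology sheaves of $\cK$ are locally constant on
$\{s=0\}\setminus\{0\}$, and on the complement of a curve
$\Delta\supset\{s\tau=0\}$.

\smallskip\noindent
{\rm (iii)} The restriction of $\cK[-1]$ to a line $\tau=\tau_0\ne0$ has
its vanishing cycles at the points $s\ne0$ concentrated in degree $0$.}

\medskip\noindent
{\it Proof.}
Let $r$ be the square of the distance from $x$. By the transversality,
we can choose $\varepsilon$ so that $(\tau,r)$ is a submersion on the
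stratum through $y$, at every point $y\ne x$ of
$\Phi^{-1}(0)\cap B_{\varepsilon}$. Near such a point, Whitney's
condition $(a)$ shows that $(\tau,r)$ is a submersion on every stratum
in $g^{-1}(0)$. Condition $(a_g)$ shows that $(g,\tau,r)$ is a
submersion on every other stratum. By compactness these statements hold
on the closed shell between the radii $\varepsilon'$ and $\varepsilon$,
over a small neighborhood of the origin. Proper base change and Thom's
isotopy lemma now give (i).

Let $\Gamma$ be the closure of the critical locus of $\Phi$ on the
strata outside $g^{-1}(0)$. We have just seen that
$\Gamma\cap\Phi^{-1}(0)\cap B_{\varepsilon}\subset\{x\}$. Hence $\Gamma$
is finite over a neighborhood of the origin, and $\dim\Gamma\le1$ by
Sard's theorem. The isotopy lemma gives (ii) with
$\Delta=\Phi(\Gamma)\cup\{s\tau=0\}$.

For small $\tau_0\ne0$, the restriction of $M[-1]$ to
$\tau^{-1}(\tau_0)$ is perverse. The critical points of $g$ on it with
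small nonzero critical value are isolated, and there are none on the
boundary sphere. Their vanishing cycles are perverse sheaves with finite
support. This gives (iii).

\medskip\noindent
{\bf 2.4.~Proof of Proposition~(2.1).}
We join the two orders of specialization by a chain of rational curves,
and apply Lemma~(2.2) to each of them.

Choose positive integers $e,m$ such that, after the base change
$\tau=\rho^e$, every branch of $\Delta$ other than the axes has the form
$s=\kappa\rho^k+\cdots$ with $\kappa\ne0$ and $k\in\{1,\dots,m\}$. Put
$z_k=s/\rho^k$. Let $S$ be the blow-up of the $(s,\rho)$-plane with the
charts
$$
(z_k,1/z_{k+1})\quad(0\le k<m),\qquad(z_m,\rho).
$$
The divisor of $\rho$ on $S$ is a reduced chain $E_0\cup\dots\cup E_m$,
and $z_k$ is a coordinate on $E_k$. The curve $E_0$ is the strict
transform of the $s$-axis, and $E=E_1\cup\dots\cup E_m$ is the fiber
over the origin. The node $p_k=E_k\cap E_{k+1}$ is the point $0$ of
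$E_k$ and the point $\infty$ of $E_{k+1}$. Let $p_m$ be the point $0$ of
$E_m$. The strict transforms of the above branches avoid
$p_0,\dots,p_m$.

Pull $M$ back to the part $\{\rho\ne0\}$ of $Z\times_{\bC^2}S$, which is
\'etale over $Z$. Let $\Psi$ be the result of applying $\psi_{\rho}$.
Define $\Psi^{\gamma}$ in the same way from the module $M^{\gamma}$ of
(1.1). The restriction $N$ of $\Psi$ to $\{x\}\times E$ is a complex of
mixed Hodge modules. Let $N_k$ be its restriction to
$E_k\setminus\{0,\infty\}$ for $1\le k\le m$. Since $s=\rho^kz_k$, the
corresponding restriction of $\Psi^{\gamma}$ is
$N_k\otimes L_{\gamma}$.

A stalk at a point of $\{x\}\times E$ is an inductive limit over
$\varepsilon$ and over neighborhoods in $S$. By Lemma~(2.3)(i), the
limit over $\varepsilon$ is stationary. Consequently the underlying
complexes of all the stalks below are calculated by replacing $M$ with
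$\cK$ and performing the same operations on $S$. We use this to check
that certain morphisms of complexes of mixed Hodge structures are
isomorphisms.

In particular, $\varphi_{z_k-\kappa}N_k$ for $\kappa\ne0$ is the
relative cohomology of $\cK[-1]$ on a small disk around $z_k=\kappa$
modulo a boundary point, with $\rho\ne0$ fixed and very small. By
Lemma~(2.3)(iii) it is concentrated in degree $0$. So Lemma~(2.2) gives
$$
\spc\psi_{\infty}N_k-\spc\psi_0N_k+\hp R(N_k)\succeq0\qquad(1\le k\le m).
\leqno(2.4.1)
$$

Consider a node $p_k$ with $k<m$. Near it, the pull-back of $\cK$ has
locally constant cohomology outside $\{\rho=0\}$. The Milnor fiber of
$\rho$ is an annulus, which retracts onto either of its ends. Hence the
adjunction morphism from $\Psi^{\gamma}$ to the direct image of its
restriction over either punctured branch is an isomorphism at $(x,p_k)$.
By (1.1.4), the polynomial $(t-1)^{-1}\hp\Psi^{\gamma}_{(x,p_k)}$ is
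then equal to $\hp$ of the $\be(-\gamma)$-eigenspace of the nearby
cycles along either branch. Over $E_0\setminus\{p_0\}$ we have
$\Psi^{\gamma}=\psi_{\tau}M\otimes g^*L_{\gamma}$. Letting $\gamma$
vary, we obtain
$$
\spc(\psi_g\psi_{\tau}M)_x=\spc\psi_{\infty}N_1,\qquad
\spc\psi_0N_k=\spc\psi_{\infty}N_{k+1}\quad(1\le k<m).
\leqno(2.4.2)
$$

Near $p_m$, the pull-back of $\cK$ is constructible with respect to the
coordinate cross $\{z_m\rho=0\}$. For such a complex, $\psi_{\rho}$
commutes with restriction to $\{z_m=0\}$ and with the direct image from
$\{z_m\ne0\}$. Let $i$ be the inclusion of $g^{-1}(0)$ in $Z$. The
adjunction morphisms therefore give
$$
\Psi_{(x,p_m)}\cong(\psi_{\tau}i^*M)_x,\qquad
(\psi_{\tau}i^*M^{\gamma})_x\cong\Psi^{\gamma}_{(x,p_m)}
\cong\big(j_*(N_m\otimes L_{\gamma})\big)_0.
\leqno(2.4.3)
$$
Applying (1.1.1) to the two ends of the second formula, we find
$$
\spc\psi_0N_m=\spc(\psi_{\tau}\psi_gM)_x.
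\leqno(2.4.4)
$$
As $\hp\psi_{\infty}N_k=\hp\psi_0N_k$ for every $k$, (2.4.2) and (2.4.4)
prove (2.1.1).

Finally, $\boR\Gamma(E,N)=(\psi_{\tau}M)_x$ by proper base change. The
curve $E$ is the disjoint union of $p_m$ and the $E_k\setminus\{p_k\}$
for $1\le k\le m$. The isomorphism at the node $p_{k-1}$ with $\gamma=0$
shows that $\boR\Gamma_c(E_k\setminus\{p_k\},N)=R(N_k)$. With (2.4.3)
this yields
$$
\sum_{k=1}^m\hp R(N_k)=\hp(\psi_{\tau}M)_x-\hp(\psi_{\tau}i^*M)_x.
$$
By this equality, (2.4.2) and (2.4.4), the sum of the inequalities
(2.4.1) reads
$$
\spc(\psi_g\psi_{\tau}M)_x+\hp(\psi_{\tau}M)_x\succeq
\spc(\psi_{\tau}\psi_gM)_x+\hp(\psi_{\tau}i^*M)_x.
$$
In view of (1.1.1) and (1.1.3), this is (2.1.2).

\bigskip\bigskip
\centerline{\bf 3. Proofs of the theorems}

\bigskip
We now derive the statements of the introduction, keeping the notation
$g_i$, $M_i$ of (1.3). By Bertini's theorem, $\{g_1=\dots=g_i=0\}$ is a
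transversal intersection outside $X$. So for $i<c$ the module $M_i$ is
its shifted constant sheaf outside $X$.

\medskip\noindent
{\bf 3.1.~Proof of Theorem~1.}
The independence is Prop.~(1.4), and the coefficients are dimensions. By
(1.1.2),
$$
\bD M_{c-1}\cong M_{c-1}(n-c+1)=M_{c-1}(d+1).
$$
Apply (1.1.2) twice more. Put $a'=1-a$ if $a\ne0$ and $a'=0$ otherwise,
and define $b'$ likewise. We find that $\Gr_F^pH_d^{a,b}$ is dual to
$\Gr_F^{p'}H_d^{a',b'}$, where
$$
p+p'=d+1-(a+a')-(b+b').
$$
This is the symmetry in (i), and it preserves the condition $a\ne0$.

For an isolated complete intersection singularity of codimension
$c\ge2$, each $X_i=\{g_1=\dots=g_i=0\}$ is smooth outside $x$. Thus
$M_{c-1}=\psi_{g_{c-1}}\bQ_{X_{c-2}}[d+2]$. The module $M_c$ is
supported at $x$, so $\varphi_hM_c=M_c$ with trivial monodromy. Hence
$$
H_d=\varphi_{g_c}\psi_{g_{c-1}}\bQ_{X_{c-2}}[d+2].
$$
This is the mixed Hodge structure used in [9], and our exponents are
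those of [9] as recalled in [7], Remark~(1.3)(iv). For $c=1$ we get the
Milnor cohomology of $g_1$. This proves (ii).

For (iii), let $x$ be singular, and take an embedding with
$\cI_X\subset\fm^2$. If $c=1$, then $X$ is a hypersurface and (ii)
applies. If $c\ge2$, then $\fj\subset\fm^2$. The components of $X_{c-1}$
have dimension greater than $d$, so $x$ lies in the support of
$M_{c-1}$. For a perverse sheaf $M$, the support of $\varphi_gM$
consists of the points of $g^{-1}(0)$ at which $dg$ belongs to the
microsupport of $M$, see [12]. Since $dg_c$ and $dh$ vanish at $x$, two
applications of this fact give $H_d\ne0$.

\medskip\noindent
{\bf 3.2.~Theorem.} {\it Let $C$ be a smooth curve with a local
parameter $\tau$ at a point $0$. Let $\cX\subset Y\times C$ be a closed
subscheme and $\fQ\supset\cI_{\cX}$ an ideal, with restrictions
$X_{\tau}$, $\fq_{\tau}$ to the fibers. Assume that the zero set of
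$\fq_0$ is $\{x\}$, and that the pair $(Y\times C,\cX)$ is analytically
locally a product over $C$ at every point $(y,0)$ with $y\ne x$. Then
for every $d$ and small $\tau\ne0$,
$$
\Sp_d(X_0,\fq_0,x)\succeq\sum_y\Sp_d(X_{\tau},\fq_{\tau},y),
$$
where $y$ runs over the zeros of $\fq_{\tau}$ near $x$. The same holds
for $\Sp_d^{\flat}$.}

\medskip\noindent
{\it Proof.}
Define $G_i$, $\cM_i$ on $Y\times C\times A$ as in (1.3), using
generators of $\cI_{\cX}$ and $\fQ$, and $c=n-d$. Take the canonical
stratification adapted to all these modules and functions.

We first show that it is transversal to $\{\tau=0\}$ over any $y\ne x$.
In suitable analytic coordinates, $\cI_{\cX}$ has a minimal system of
generators $f'=(f'_1,\dots,f'_q)$ independent of $\tau$. We have $f=Uf'$
for a matrix $U$ of rank $q$, and $\fQ$ is the unit ideal. So the
entries of $(v_{ik})U$, together with $G_{c+1}$, are part of a
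coordinate system along $A$. In these coordinates all the $G_i$ are
independent of $\tau$, and so is the stratification by (1.2)(c).

Choose $v\in A$ general for $(X_0,\fq_0)$ in the sense of (1.3). By
generic smoothness we may also assume that $v$ is a regular value of the
projection of each stratum to $A$, and of its intersection with
$\{\tau=0\}$ outside $\{x\}\times A$. Let $g_i$, $M_i$ now denote the
restrictions to $Z=Y\times C\times\{v\}$. Then each pair
$(M_{i-1},g_i)$ satisfies the hypothesis of Prop.~(2.1). Let $M_i^0$ be
the modules on $Y$ constructed from the $g_i|_{\tau=0}$.

We work in the Grothendieck group of mixed Hodge modules on $Y$. A class
which vanishes on $Y\setminus\{x\}$ is the class of a virtual mixed
Hodge structure at $x$, and is equal to its own stalk. Write
$[M]\sim[M']$ if the difference is such a class and has $\hp=0$. We
claim that
$$
[\psi_{\tau}M_i]\sim[M_i^0]\qquad(0\le i<c).
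\leqno(3.2.1)
$$
This is clear for $i=0$. For $i>0$, (1.2)(b) and (2.1.1) give
$[\psi_{\tau}M_i]\sim[\psi_{g_i}\psi_{\tau}M_{i-1}]$. The last class
equals $[M_i^0]$ by induction, because $\psi_{g_i}$ kills the modules
supported at $x$.

On such modules $\varphi_{g_c}$ is the identity, with trivial monodromy.
Hence (3.2.1), (1.2)(b) and (2.1.2) imply
$$
[M_c^0]=[\psi_{\tau}M_c]+\delta,\qquad\spc\delta\succeq0.
$$
Here the classes include the semisimple monodromy of $g_c$, and $\delta$
is supported at $x$. Applying $\varphi_h$, we get
$$
\Sp_d(X_0,\fq_0,x)=\spc\delta+
\sum_{0\le a<1}t^a\,\spc\,(\varphi_h\psi_{\tau}M_c)_{x,\be(a)}.
\leqno(3.2.2)
$$
In the sum, the eigenspaces refer to $g_c$ and $\spc$ refers to $h$.
Now apply (2.1.2) to $(M_c,h)$ on each of these eigenspaces:
$$
\spc\,(\varphi_h\psi_{\tau}M_c)_{x,\be(a)}\succeq
\spc\,(\psi_{\tau}M_{c+1})_{x,\be(a)}.
\leqno(3.2.3)
$$

The support of $M_{c+1}$ is finite over $C$ near $x$. On its punctured
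branches $M_{c+1}$ is a shifted variation of mixed Hodge structure.
Passing to the limit does not change the dimensions of $\Gr_F^p$ of the
eigenspaces. For small $\tau\ne0$, the point $(\tau,v)$ is a regular
value of the projection of every stratum to $C\times A$. By (1.2)(b),
the fiber of this variation at $(y,\tau)$ is thus a general fiber $H_d$
for $(X_{\tau},\fq_{\tau},y)$. So the right-hand sides of (3.2.3),
multiplied by $t^a$, add up to $\sum_y\Sp_d(X_{\tau},\fq_{\tau},y)$.
This proves the first inequality.

For $\Sp_d^{\flat}$, formula (3.2.2) holds with $\hp$ in place of $\spc$
inside the sum. Using the intervals $[p,p+1)$ in (3.2.3), we get the
corresponding inequality for $\hp$, coefficient by coefficient. The
second inequality follows in the same way.

\medskip\noindent
{\bf 3.3.~Proofs of Theorem~2 and Corollary~1.}
Embed the family locally in $Y\times C$. By flatness it is smooth over
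$C$ along $X_0\setminus\{x\}$. So the product condition of Th.~(3.2)
holds after shrinking $Y$. Let $\fQ$ be generated by $\cI_{\cX}$ and the
minors of size $n-d$ of the relative Jacobian matrix. Then $\fq_0$ is
the Jacobian ideal of $X_0$. Each point $y$ in Theorem~2 is an isolated
singularity of $X_{\tau}$ with Jacobian ideal $\fq_{\tau}$. Any other
zeros of $\fq_{\tau}$ contribute polynomials with nonnegative
coefficients, and can be omitted. This proves Theorem~2.

For Corollary~1, let $\tau$ be the linear form defining the hyperplane.
It is a flat function on the affine cone of $V$. Its special fiber is
$K$, and its other fibers are isomorphic to the complement of the
hyperplane in $V$. All their singular points tend to the vertex as
$\tau\to0$, so Theorem~2 applies.

\medskip\noindent
{\bf 3.4.~Proof of Theorem~3.}
Let $\pi:Y'\to Y$ be a projective log resolution of $\cI_X$ which over
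$Y\setminus\{x\}$ is the blow-up of $X\setminus\{x\}$. Write
$$
\cL=\cI_X\cO_{Y'}=\cO_{Y'}(-D),\qquad{\rm div}(g_i\circ\pi)=D+D_i.
$$
The $D_i$ are general members of a base point free system of sections of
$\cL$. So $R=D_1\cap\dots\cap D_{c-1}$ is smooth of dimension $d+1$ (or
empty), and it is transversal to $D+D_c$. The modules $M_{c-1}$ and
$\pi_*\bQ_R[d+1]$ agree where $g_c\ne0$. Hence
$$
\varphi_{g_c,\ne1}M_{c-1}=\pi_*\psi_{g_c,\ne1}\bQ_R[d+1].
\leqno(3.4.1)
$$
The complex $\psi_{g_c,\ne1}\bQ_R$ has zero stalk wherever the normal
crossing divisor $D+D_c$ has a component of multiplicity one. This is
the case along $D_c$ and outside $\pi^{-1}(x)$. Thus (3.4.1) is
supported at $x$, and $\varphi_h$ leaves it unchanged, with $b=0$. So it
is the part of $H_d$ with $a\ne0$. This proves the first assertion.

For (i), take $0<\varepsilon\ll1$ and put
$$
\cQ=\omega_{Y'}(-\lfloor(\beta-\varepsilon)D\rfloor)\big/
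\omega_{Y'}(-\lfloor\beta D\rfloor),\qquad P(i)=\chi(\cQ\otimes\cL^i).
$$
The sheaf $\cQ$ is a line bundle on a reduced divisor in $\pi^{-1}(x)$.
So $P$ is a polynomial of degree at most $n-1$. By local vanishing
([11], 9.4.1 and 9.4.4),
$$
P(i)=\dim\cG(Y,(\beta+i)X)_x\qquad(i\in\bN).
$$
By [6], the first nonzero Hodge piece of the right $\mathcal D$-module
underlying $\psi_{g_c,\be(-\beta)}\bQ_R[d+1]$ is
$\omega_R\otimes\cG(R,\beta(D+D_c)|_R)$. Since $\beta<1$, adjunction
identifies it with $\cQ\otimes\cL^{c-1}|_R$. By (3.4.1) and the
strictness of the direct image, its Euler characteristic is
$\dim\Gr_F^dH_d^{1-\beta,0}=m_{d,d+1-\beta}$. This equals $m_{d,\beta}$
by Theorem~1(i). The Koszul resolution of $\cO_R$ now gives
$$
m_{d,\beta}=\sum_{k=0}^{c-1}(-1)^{c-1-k}\binom{c-1}{k}P(k).
$$
This is the finite difference of $P$ at $0$ of order $c-1=n-1-d$. So (i)
is Newton's interpolation formula.

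For (ii) and (iii), let $\sigma:\pi^{-1}(x)\to\bP^{r-1}$ be the morphism
defined by $f$. Its image is $\bP((N_XY)_x)$. Let $l_i$ be the linear
form on $\bC^r$ such that $g_i=l_i(f)$. Let $\nu_X\bQ_Y$ be the Verdier
specialization [23]. The open set $\{l_c\ne0\}$ of the deformation to
the normal cone is the product of $\bC^*$ with a chart of the blow-up of
$X$, and the deformation parameter is $g_c/l_c$ there. For
$\xi\in(N_XY)_x$ with $l_c(\xi)=1$, proper base change therefore gives
$$
(\nu_X\bQ_Y)_{\xi}[d]=
\boR\Gamma\big(\sigma^{-1}[\xi],\,\psi_{g_c}\bQ_{Y'}[d+1]\big).
\leqno(3.4.2)
$$
If $[\xi]$ lies on the linear space $W=\{l_1=\dots=l_{c-1}=0\}$, we may
replace $Y'$ by $R$ in this formula, by transversality.

For $\lambda\ne1$, let $\Sigma_{\lambda}\subset\bP^{r-1}$ be the closure
of the set of $[\xi]$ such that $\lambda$ is an eigenvalue on
$(\nu_X\bQ_Y)_{\xi}$. Suppose $\dim\Sigma_{\lambda}\le c-1$. Then
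$W\cap\Sigma_{\lambda}$ is finite and avoids $\{l_c=0\}$. By (3.4.1) and
(3.4.2), the $\lambda$-eigenspace of $H_d$ for $g_c$ is
$$
\bigoplus_{[\xi]\in W\cap\Sigma_{\lambda}}(\nu_X\bQ_Y)_{\xi,\lambda}[d].
\leqno(3.4.3)
$$
If $\Sigma_{\lambda}$ is empty, this vanishes for every $d$. Otherwise
it is nonzero for $c=\dim\Sigma_{\lambda}+1$. The monodromy of
$\nu_X\bQ_Y$ is trivial on the zero section and over $X\setminus\{x\}$.
By [5], Cor.~2.8, its eigenvalues over a small neighborhood of $x$ are
the numbers $\be(-\alpha)$ for the roots $\alpha$ of $b_{f,x}(-s)$. This
set is stable under complex conjugation, so (ii) follows.

Finally let $c=\dim(N_XY)_x$. Then $W$ meets each $\bP(\Lambda)$ of
maximal dimension in $\deg\bP(\Lambda)$ general points, and misses the
other components. At such a point, $m_{\Lambda,\alpha}$ is by definition
the coefficient of $t^{d+1-\alpha}$ in $\spc((\nu_X\bQ_Y)_{\xi}[d])$,
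see [7], (1.2.1). Thus (iii) follows from (3.4.3) and the symmetry of
$\Sp'_d$.

\medskip\noindent
{\bf 3.5.~Proof of Corollary~2.}
Apply Th.~(3.2) with $\fQ$ the ideal of the section. The difference $P$
of the two sides, for $\Sp_k$ or for $\Sp^{\flat}_k$, satisfies
$P\succeq0$ and $P(1)=0$. The integral translates of any interval
$[\alpha,\alpha+1)$ partition $\bR$. So the sum of the coefficients of
$P$ over each such interval is zero. Taking for $\alpha$ the largest
exponent, we see that $P=0$. By (3.4), $\Sp'_k$ is the part of
$\Sp_k^{\flat}$ with non-integral exponents, so it is constant too. The
last assertion follows from Theorem~3(i).

\bigskip\bigskip
\centerline{\bf 4. Examples}

\bigskip
We end with two calculations and a comment on the hypotheses.

\medskip\noindent
{\bf 4.1.~Example.}
Let $X\subset\bC^4$ be the cone over the twisted cubic, so that $c=d=2$.
Then $g_1$ defines a smooth quadric $Q\subset\bP^3$. On it $g_2$ cuts
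out a curve $B$, the union of the cubic and a secant line. Let
$\ell_1,\ell_2\subset X$ be the lines over the two nodes of $B$. Outside
the origin, $M_2$ is supported on these lines, and is given by the
vanishing cycle of a plane node. By homogeneity its monodromy along
$\ell_i\setminus\{0\}$ is a power of the monodromy of the node, hence is
trivial. Thus
$$
[M_2]=[\bQ_{\ell_1}(-1)[1]]+[\bQ_{\ell_2}(-1)[1]]+\delta,
$$
with $\delta$ supported at the origin.

The module $M_1$ is an extension of $\bQ_{\{0\}}(-2)$ by
$\bQ_{\{g_1=0\}}[3]$. The first of these contributes $t^2$ to
$\spc(M_2)_0$. The second contributes the reduced cohomology of the
Milnor fiber $\{g_1=0,\,g_2=1\}$, which is a double covering of
$Q\setminus B$. Its invariant part gives $t^2$. Its anti-invariant part
gives $2t^{3/2}$, because $\chi(Q\setminus B)=2$ and the double covering
of $Q$ branched along $B$ is a nodal rational surface. Each line has
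stalk $-t$. So $\spc\delta=2t+2t^{3/2}+2t^2$, and this is
$\Sp_2(X,\fm,0)$.

The Jacobian ideal is generated by quadrics, so $h$ has order $2$ on
each $\ell_i$. Each line then adds $t^{3/2}$, and
$$
\Sp(X,0)=2t+4t^{3/2}+2t^2,\qquad\Sp'_2=2t^{3/2}.
$$
The stalk $\spc(M_2)_0=2t^{3/2}+2t^2$ is not symmetric. This shows the
role of $\varphi_h$.

\medskip\noindent
{\bf 4.2.~Example.}
Let $Y=\bC^2$ and $\cI_X=\fm^k$, and let $\beta=q/k$ with $0<q<k$. For
$d=1$ we get the spectrum of an ordinary $k$-fold point, so
$m_{1,\beta}=q-1$. For $d=0$, the Milnor fiber $\{g_1=0,\,g_2=1\}$
consists of $k$ orbits of length $k$, so $m_{0,\beta}=k$.
Theorem~3(i) gives
$$
\dim\cG(Y,(\beta+i)X)_0=q-1+ik.
$$
This is the dimension of the space of forms of degree $q+ik-2$, as
expected. By Theorem~3(iii), the spectrum of [7] records only the
leading coefficient $k$.

\medskip\noindent
{\bf 4.3.~Remark.}
The product condition in Th.~(3.2) cannot be dropped. The double line
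$\{x_1^2=0\}\subset\bC^2$ has the flat deformations
$\{x_1^2+\tau x_2^k=0\}$, whose Milnor numbers are unbounded as $k$
grows. So no extension of Steenbrink's spectrum with finitely many terms
is semicontinuous under all flat deformations of non-isolated
singularities.

\end{document}
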